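\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Hilbert--Schmidt stability and unitary expansion of coset complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

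\begin{abstract}
Coboundary expansion with non-Abelian coefficients is usually measured in the discrete metric. We study coefficients in the unitary groups $\U(n)$ with the normalized Hilbert--Schmidt metric, uniformly in $n$, where the question becomes one of group stability. We prove that Kac--Moody groups with sparse diagrams over large finite fields are flexibly Hilbert--Schmidt stable, with a linear rate. The same follows for the higher rank lattices $\SL_N(\F_q[t,t^{-1}])$ with $N\ge 8$ and $q$ large, and their bounded degree coset complexes are cocycle expanders over all the groups $\U(n)$ at once. It also follows that the finitely presented simple groups of type $E_{10}$ over large finite fields are not hyperlinear. The proof corrects a single commutation relation, and uses spectral expansion to show that the correction barely disturbs the other relations.
\end{abstract}

\section{Introduction}

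Kaufman, Oppenheim and Weinberger \cite{KOW} proved that a variant of the coset complexes of \cite{KO18} has $1$-coboundary expansion over any given finite group, once the underlying prime is large. In that result two different coefficients are always at distance $1$. In this paper the coefficients are unitary matrices of arbitrary size, and a cochain may be slightly wrong on every triangle. We show that, for a related family of coset complexes, such a cochain is still close to a cocycle. We obtain this from a stability theorem for the groups behind the complexes.

\subsection{Our contribution}

For a matrix $A$ put $\|A\|_n=(\frac1n\operatorname{tr}A^*A)^{1/2}$. Matrices of different sizes are compared by padding with zeros. A finitely presented group is \emph{flexibly Hilbert--Schmidt stable} if for every $\delta>0$ there is $\eps>0$ with the following property, for all $n$. Any assignment of matrices in $\U(n)$ to the generators that satisfies the relators up to $\eps$ in $\|\cdot\|_n$ is $\delta$-close to a unitary representation of dimension between $n$ and $(1+\delta)n$. The rate is \emph{linear} if $\eps$ can be taken proportional to $\delta$. A countable group is \emph{hyperlinear} if it embeds in a metric ultraproduct of the groups $(\U(n),\|\cdot\|_n)$.

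\begin{theorem}[Main Theorem -- informal, see Section \ref{sec:main}]
Let $N\ge 8$ and let $q$ be a prime power that is large enough with respect to $N$.
\begin{enumerate}
\item The group $\SL_N(\F_q[t,t^{-1}])$ is flexibly Hilbert--Schmidt stable with a linear rate.
\item Its quotients $\SL_N(\F_{q^s})$, $s\ge2$, carry coset complexes of uniformly bounded degree with $1$-cocycle expansion over $(\U(n),\|\cdot\|_n)$. The expansion constant is independent of $n$ and $s$, and the cocycle is allowed to have slightly larger dimension.
\item The Kac--Moody group of type $E_{10}$ over $\F_q$ has no non-trivial homomorphism to a metric ultraproduct of the groups $(\U(n),\|\cdot\|_n)$. In particular, it is not hyperlinear.
\item The affine Kac--Moody group of type $\widetilde A_{N-1}$ over $\F_q$, which is a finite central extension of $\SL_N(\F_q[t,t^{-1}])$, is not hyperlinear.
\end{enumerate}
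\end{theorem}

All four statements come from one local to global theorem for amalgams of finite groups (Theorem \ref{thm:ltg}), whose proof uses only finite dimensional linear algebra.

\subsection{Significance of expansion over the unitary groups}

\textbf{Expansion in the discrete metric.} Coboundary expansion over permutation groups is the global ingredient of low soundness agreement tests, and it was the motivation of \cite{KOW}. That direction has since been developed in \cite{OS25,DOV26}, and bounded degree coboundary expanders over $\F_2$ are now available in every dimension \cite{OAI26}. The local to global theorems used in this area \cite{EK24,DD24} treat each face as either right or wrong.

\textbf{Normalized metrics.} Chapman and Lubotzky \cite{CL24} studied expansion over all the symmetric groups at once, in the normalized Hamming metric, and related it to group stability and soficity. The Hilbert--Schmidt metric is the non-commutative counterpart. Here the errors need not be located on a set of faces, or even on a set of basis vectors, so there is nothing discrete to count.

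\textbf{Stability and property (T).} Becker and Lubotzky \cite{BL20} showed that an infinite hyperlinear group with property (T) is never Hilbert--Schmidt stable if the dimension must be kept fixed. They proposed the flexible notion. Obstructions to it were found in \cite{ISW20}. We know of no earlier example of an infinite residually finite group with property (T) that is flexibly Hilbert--Schmidt stable. The lattices $\SL_N(\F_q[t,t^{-1}])$ above are such examples.

\textbf{Hyperlinear groups.} The von Neumann algebra of a non-hyperlinear group does not embed in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. Thus items (3) and (4) give counterexamples to the Connes embedding problem \cite{Con76}. That problem was first answered through complexity theory \cite{JNVWY20}, by an argument that does not produce a group. Item (4) also shows that hyperlinearity is not preserved by finite central extensions.

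\subsection{Comparison to similar results}

De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT20} used Garland's vanishing theorem to prove stability of $p$-adic lattices in the \emph{unnormalized} Hilbert--Schmidt norm, and deduced non-approximability of central extensions of the kind found by Deligne \cite{Del78}. Their iteration needs the unnormalized defect to be small. Our iteration works for a defect of any size, which is what the normalized problem requires.

It was known that flexible stability of suitable lattices would yield non-approximable groups. See \cite{BB20,GT24} for permutations and \cite{Dog23} for unitaries. The deduction of (3) and (4) from stability follows this pattern, and our contribution is the stability theorem itself. Approximation problems for groups have moved quickly in 2026, including an announcement by OpenAI of a non-sofic group. We use nothing from these developments, and we do not claim priority for the bare existence of a non-hyperlinear group.

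Several of our tools are known. Rounding for a finite group is due to Gowers and Hatami \cite{GH17}, see also \cite{DOT19}. De la Salle \cite{dlS22} combined it with spectral gaps to treat almost commuting representations. The random spectral threshold is Connes' trick \cite{Con76}. Angles between spaces of fixed vectors are used as in \cite{DJ02,EJ10}. Presentations of uniformly bounded area were used for coboundary expansion in \cite{KO21}. The new step is Lemma \ref{lem:transition}.

Our results have limitations. We do not compute the lower bound on $q$. We do not treat small rank, $\SL_N(\mathbb Z)$, or the particular unipotent coset complexes of \cite{KOW}. Also, item (2) gives closeness to a cocycle and not to a coboundary.

\subsection{Proof overview}

Our groups are generated by finite groups $G_l$ attached to the nodes of a graph, and each relation involves at most two nodes. We argue by induction on the number of nodes. Let $\rho$ satisfy the relations up to $\eps$ in the unnormalized norm.

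\paragraph{Removing two nodes.} Choose nodes $u,v$ at distance at least $4$. By induction, $\rho$ is close to a representation $\alpha$ of the group without $v$, and to a representation $\beta$ of the group without $u$. The relation left to correct is that $G_u$ commutes with $G_v$.

\paragraph{A canonical correction.} Let $J$ be a set of at most four nodes containing $u$ and $v$. The group of $J$ is a direct product $A\times B$ with $G_u\le A$ and $G_v\le B$. In the language of complexes, the corresponding link is a complete bipartite graph, and $\alpha,\beta$ twist its adjacency operator. The singular vectors whose squared singular value exceeds a threshold $\theta$ span an exact representation $\pi_J$ of $A\times B$, which is $O(\eps)$-close to $\rho$.

\paragraph{The correction hardly depends on $J$.} Adding a node to $J$ replaces an average over one finite group by an average over a larger one. The operator being averaged is \emph{exactly} invariant under a third group, and is $O(\eps)$-close to being invariant under all of them. Spectral expansion with parameter $\lambda$ then says that the two averages differ by $O(\lambda\eps)$. For a random $\theta$, the representations $\pi_J$ therefore agree up to $O(\sqrt\lambda\,\eps)$.

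\paragraph{Iteration.} Each relation is supported in some $J$, so the $\pi_J$ together satisfy all the relations up to $O(\sqrt\lambda\,\eps)$. The implied constants do not depend on $q$, while $\lambda=2q^{-1/2}$. For large $q$ the defect is halved, and repeating the step gives a representation.

\section{Background}

\subsection{Norms}

Fix a separable infinite dimensional complex Hilbert space $\cH$. For operators, $\|\cdot\|$ is the \emph{unnormalized} Hilbert--Schmidt norm and $\|\cdot\|_\op$ is the operator norm. A \emph{contraction} has $\|\cdot\|_\op\le1$. We write $X\approx_\eps Y$ if $\|X-Y\|\le C\eps$. The allowed dependence of $C$ is specified in each section. It never depends on a dimension or on the order of a group. The relation $\approx_\eps$ is preserved by adjoints, averages, and multiplication by operators of bounded operator norm. Spaces of functions on a finite group carry the normalized $L^2$ norm unless stated otherwise.

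\subsection{Amalgams and almost representations}

Let $\cD$ be a finite graph with set of nodes $I$. A \emph{system} over $\cD$ consists of a finite group $G_l$ for each node, and a finite group $G_{\{l,l'\}}$ for each pair of nodes. The latter is generated by copies of $G_l$ and $G_{l'}$ that intersect trivially, and equals $G_l\times G_{l'}$ if $l,l'$ are not adjacent. Put $G_\emptyset=\{1\}$ and $G_{\{l\}}=G_l$.

For $J\subseteq I$, let $\Sigma_J$ be the union of the groups $G_e$ with $e\subseteq J$, $|e|\le2$, glued along the inclusions. The \emph{amalgam} $\Gamma_J$ is generated by $\Sigma_J$, subject to the multiplication tables of these groups. There are natural maps $\Gamma_{J'}\to\Gamma_J$ for $J'\subseteq J$. If $J=J_1\sqcup J_2$ with no edges between the parts, then $\Gamma_J=\Gamma_{J_1}\times\Gamma_{J_2}$.

\begin{definition}
An \emph{$\eps$-representation} of $\Gamma_J$ is a map $\rho$ from $\Sigma_J$ to the Hilbert--Schmidt contractions of $\cH$ such that
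$$\|\rho(g)\rho(h)-\rho(gh)\|\le\eps,\qquad \|\rho(g^{-1})-\rho(g)^*\|\le\eps$$
whenever $g,h$ lie in a common $G_e$. We say that $\Gamma_J$ is \emph{$C$-stable} if for every $\eps\ge0$ and every $\eps$-representation $\rho$ there is a $0$-representation $\pi$ with $\|\rho(g)-\pi(g)\|\le C\eps$ for all $g\in\Sigma_J$.
\end{definition}

If $\pi$ is a $0$-representation, then $\pi(1)$ is a projection of finite rank, and $\pi$ is a unitary representation of $\Gamma_J$ on its range, extended by zero. Note that $\eps$ is not assumed to be small. A \emph{uniform} $\eps$-representation of a finite group $K$ is a map on all of $K$ that satisfies the two inequalities for all $g,h\in K$.

\subsection{Angles}

In a given unitary representation, $E_{J}$ denotes the orthogonal projection on the vectors fixed by $\Gamma_J$, and $E_l=E_{\{l\}}$.

\begin{definition}
A system is \emph{$(\lambda,D)$-regular} if the following hold.
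\begin{enumerate}
\item[(R1)] For $l\ne l'$, in every unitary representation of $G_{\{l,l'\}}$ we have $\|E_lE_{l'}-E_{\{l,l'\}}\|_\op\le\lambda$.
\item[(R2)] For $|J|\le3$, every element of $\Gamma_J$ is a product of at most $D$ elements of $\bigcup_{l\in J}G_l$. In particular $\Gamma_J$ is finite. Moreover, $\Gamma_{J'}\to\Gamma_J$ is injective for $J'\subseteq J$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:angles}
Assume (R1) and $\lambda|I|\le\frac12$. In every finite dimensional unitary representation of $\Gamma_J$:
\begin{enumerate}
\item $\|\xi-E_J\xi\|^2\le2\sum_{l\in J}\|\xi-E_l\xi\|^2$ for every vector $\xi$.
\item If $|J|\le3$ and $l\neq l'$ are in $J$, then $\|E_{J\setminus l}E_{J\setminus l'}-E_J\|_\op\le3\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P_l=1-E_l$. Two projections decompose the space into invariant blocks of dimension at most $2$. On an irreducible block of dimension $2$, the operator $P_l+P_{l'}$ has eigenvalues $1\pm c$ with $0\le c\le\lambda$. On blocks of dimension $1$ its eigenvalues are $0$, $1$ or $2$. Hence
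$$P_lP_{l'}+P_{l'}P_l=(P_l+P_{l'})^2-(P_l+P_{l'})\ge-\lambda(P_l+P_{l'}).$$
So $\Delta=\sum_{l\in J}P_l$ satisfies $\Delta^2\ge\frac12\Delta$. Its kernel is the range of $E_J$, and (1) follows.

For $|J|=2$, item (2) is (R1). Let $J=\{l,l',m\}$ and $Y=E_{\{l',m\}}E_{\{l,m\}}$. Then $P_{l'}Y=P_mY=0$. In operator norm, $Y$ is within $\lambda$ of $E_{l'}E_mE_{\{l,m\}}=E_{l'}E_lE_{\{l,m\}}$, which is within $\lambda$ of $E_{\{l,l'\}}E_{\{l,m\}}$. Thus $\|P_lY\|_\op\le2\lambda$. Since $E_JY=E_J$, item (1) gives $\|Y-E_J\|_\op\le2\sqrt2\lambda$.
\end{proof}

\subsection{Kac--Moody groups}

Given a graph $\cD$ and a field $F$, put $G_l=\SL_2(F)$. For adjacent $l,l'$ put $G_{\{l,l'\}}=\SL_3(F)$, with $G_l,G_{l'}$ embedded as the upper left and lower right blocks. An automorphism of $\SL_3(F)$ interchanges these embeddings, so their order is immaterial. Denote the amalgam by $\Gamma_\cD(F)$. This definition makes sense for infinite $F$ as well. We use the following two theorems.

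\begin{theorem}[Curtis--Tits presentation \cite{AM97,Cap07}, see also \cite{Tit87}]\label{thm:CT}
If $|F|\ge4$, then $\Gamma_\cD(F)$ is the simply connected split Kac--Moody group over $F$ with simply laced diagram $\cD$. In particular:
\begin{enumerate}
\item If $\cD$ is of finite type, it is the simply connected Chevalley group over $F$.
\item If $\cD$ is a cycle on the nodes $0,\dots,N-1$, with $N\geq 4$, it is a central extension of $\SL_N(F[t,t^{-1}])$ by $F^\times$. For $l\ge1$, the group $G_l$ maps to the block in positions $l,l+1$. The group $G_0$ maps to the group generated by the elementary matrices $e_{1,N}(at)$ and $e_{N,1}(at^{-1})$, $a\in F$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Caprace--R\'emy \cite{CR09}]\label{thm:CR}
Let $\cD$ be connected, and of neither finite nor affine type. If $q>\max\{|I|,3\}$, then the quotient of $\Gamma_\cD(\F_q)$ by its finite center is an infinite simple group.
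\end{theorem}

For $q\ge4$ the groups $\Gamma_\cD(\F_q)$ are perfect, since $\SL_2(\F_q)$ is. We also use \emph{bounded generation}: if $\cD$ is of finite type, the Bruhat decomposition writes each element of the Chevalley group as a product of at most $L$ elements of $\bigcup_l G_l$, where $L$ depends only on $\cD$.

\begin{lemma}\label{lem:regular}
If $\cD$ has no triangle and $q\ge4$, the system defining $\Gamma_\cD(\F_q)$ is $(2q^{-1/2},D)$-regular for an absolute constant $D$.
\end{lemma}

\begin{proof}
For $|J|\le3$, the group $\Gamma_J$ is a product of groups $\SL_2,\SL_3,\SL_4$ with the standard block embeddings. This gives (R2). For non-adjacent nodes (R1) is trivial, so consider $\SL_3(\F_q)$ with its blocks $G_1,G_2$.

Let $P_{ij}$ be the average over the root subgroup $\{e_{i,j}(a)\}$, and let $P$ be the average over the upper unitriangular group. The projection $P_{13}$ commutes with $P_{12}$ and $P_{23}$, and $P_{12}P_{23}P_{13}=P$. Consider an eigenspace of $\{e_{1,3}(a)\}$ with a non-trivial character. There, each $e_{2,3}(a)$ with $a\neq0$ maps the range of $P_{12}$ to an orthogonal subspace, so $P_{12}P_{23}P_{12}=q^{-1}P_{12}$. Hence $\|P_{12}P_{23}-P\|_\op\le q^{-1/2}$.

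It follows that $E_1E_2=E_1P_{12}P_{23}E_2$ is within $q^{-1/2}$ of $(E_1P)(PE_2)$. These two factors are the averages over the stabilizer of the third coordinate functional and the stabilizer of the first basis vector. The distance from their product to $E_{\{1,2\}}$ is largest in the regular representation. There it is the second normalized singular value of the graph that joins non-zero vectors to the non-zero functionals vanishing on them. This graph is a blow-up of the incidence graph of the projective plane, so the value is $\sqrt q/(q+1)\le q^{-1/2}$.
\end{proof}

\section{Rounding to a representation}

All constants in this section are absolute. For $\theta\in[\frac13,\frac23]$, let $\chi_\theta$ be the indicator of $[\theta,1]$, and let $f_\theta(s)=\chi_\theta(s)/\sqrt s$, with $f_\theta(0)=0$.

\begin{lemma}\label{lem:isometry}
Let $W:H\to H'$ be linear, where $H$ is finite dimensional and $\dim H\le\dim H'$. There is an isometry $\iota:H\to H'$ with $\|\iota-W\|\le\|W^*W-1\|$.
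\end{lemma}

\begin{proof}
Write $W=\iota|W|$ with $\iota$ an isometry, and use $|1-s|\le|1-s^2|$ for $s\ge0$.
\end{proof}

\begin{lemma}\label{lem:threshold}
Let $0\le S,S'\le1$ be operators on a finite dimensional Hilbert space, and let $\theta$ be uniform in $[\frac13,\frac23]$. For $h_\theta=\chi_\theta$ and for $h_\theta=f_\theta$,
$$\E_\theta\|h_\theta(S)-h_\theta(S')\|^2\le C\,\|S-S'\|\bigl(\|S-S'\|+\|S-S^2\|\bigr).$$
\end{lemma}

\begin{proof}
Take orthonormal eigenbases $(\xi_i),(\xi'_j)$ with eigenvalues $s_i,s'_j$. The matrix $w_{ij}=|\langle\xi_i,\xi'_j\rangle|^2$ is doubly stochastic, and for every function $h$,
$$\|h(S)-h(S')\|^2=\sum_{i,j}w_{ij}|h(s_i)-h(s'_j)|^2.$$
If $\theta$ does not separate $s$ from $s'$, then $|h_\theta(s)-h_\theta(s')|\le C|s-s'|$. Otherwise this difference is at most $\sqrt3$. The probability of separation is at most $3|s-s'|$, and it is zero unless $|s-s'|\ge\frac16$ or $s\in[\frac16,\frac56]$. Therefore
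$$\E_\theta|h_\theta(s)-h_\theta(s')|^2\le C|s-s'|\bigl(|s-s'|+s-s^2\bigr).$$
Sum with the weights $w_{ij}$ and apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:rounding}
Let $\sigma$ be a uniform $\eps$-representation of a finite group $K$. Let $\pi$ be a unitary representation of $K$ on a Hilbert space $\mathcal K$, and let $R:\cH\to\mathcal K$ be a Hilbert--Schmidt contraction with
$$\|\pi(g)R-R\sigma(g)\|\le\eps\quad(g\in K),\qquad \|R^*R-\sigma(1)\|\le\eps.$$
Put $Q=RR^*$, $S=\E_{g\in K}\,\pi(g)Q\pi(g)^*$ and $\Pi=\chi_\theta(S)$, where $\theta\in[\frac13,\frac23]$. Then $\Pi$ has finite rank and commutes with $\pi$. Moreover,
$$Q\approx_\eps S\approx_\eps S^2\approx_\eps\Pi,\qquad R^*\Pi\pi(g)R\approx_\eps\sigma(g)\quad(g\in K).$$
\end{lemma}

\begin{proof}
The operator $S$ is compact and commutes with $\pi$, which gives the first claim. Since $R\sigma(1)\approx_\eps R$,
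$$Q^2\approx_\eps R\sigma(1)R^*\approx_\eps Q,\qquad \pi(g)Q\pi(g)^*\approx_\eps R\sigma(g)\sigma(g)^*R^*\approx_\eps R\sigma(1)R^*\approx_\eps Q.$$
Hence $S\approx_\eps Q$ and $S^2\approx_\eps S$. As $|\chi_\theta(s)-s|\le3(s-s^2)$ on $[0,1]$, we get $\Pi\approx_\eps S$. Finally, $R^*\Pi\pi(g)R\approx_\eps R^*QR\sigma(g)=(R^*R)^2\sigma(g)\approx_\eps\sigma(g)$.
\end{proof}

The following is the form of the Gowers--Hatami theorem \cite{GH17,DOT19} that we need.

\begin{corollary}\label{cor:GH}
For every uniform $\eps$-representation $\sigma$ of a finite group $K$, there is a uniform $0$-representation $\sigma'$ with $\sigma'(g)\approx_\eps\sigma(g)$ for all $g\in K$.
\end{corollary}

\begin{proof}
Let $\pi$ be left translation on $L^2(K;\cH)$, and put $(R\xi)(x)=\sigma(x^{-1})\xi$. The assumptions of Lemma \ref{lem:rounding} hold with $2\eps$ in place of $\eps$. Let $W$ be the restriction of $R^*$ to the range of $\Pi$. Then $W^*W=\Pi Q\Pi\approx_\eps\Pi$ and $W\pi(g)W^*\approx_\eps\sigma(g)$. Replace $W$ by the isometry $\iota$ of Lemma \ref{lem:isometry}, and put $\sigma'(g)=\iota\pi(g)\iota^*$.
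\end{proof}

\section{Propagation of stability in the diagram}

\begin{theorem}\label{thm:ltg}
For all $C_0,D,k$ there are $\lambda_0>0$ and $C_1$ with the following property. Consider a $(\lambda,D)$-regular system on $k$ nodes with $\lambda\le\lambda_0$. Let $u,v$ be nodes at distance at least $4$, possibly in different components. If $\Gamma_{I\setminus u}$ and $\Gamma_{I\setminus v}$ are $C_0$-stable, then $\Gamma_I$ is $C_1$-stable.
\end{theorem}

Throughout this section we work under these assumptions, with $\lambda k\le\frac12$. Constants depend only on $C_0,D,k$. The theorem follows from one improvement step.

\begin{proposition}\label{prop:step}
For every $\eps$-representation $\rho$ of $\Gamma_I$ there is a $C\sqrt\lambda\,\eps$-representation $\rho'$ with $\|\rho'(g)-\rho(g)\|\le C\eps$ for all $g\in\Sigma_I$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:ltg}]
Choose $\lambda_0\le 1/(2k)$ with $C\sqrt{\lambda_0}\le\frac12$. Iterating Proposition \ref{prop:step} gives $2^{-j}\eps$-representations $\rho_j$, where $\rho_0=\rho$ and $\|\rho_{j+1}(g)-\rho_j(g)\|\le C2^{-j}\eps$. They converge in the Hilbert--Schmidt norm to a $0$-representation within $2C\eps$ of $\rho$.
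\end{proof}

We now fix $\rho$ and prove the proposition. We write $\approx$ for $\approx_\eps$.

\subsection{Two representations and an intertwiner}

By assumption there are $0$-representations $\alpha$ of $\Gamma_{I\setminus v}$ and $\beta$ of $\Gamma_{I\setminus u}$, with $\alpha\approx\rho$ on $\Sigma_{I\setminus v}$ and $\beta\approx\rho$ on $\Sigma_{I\setminus u}$. Let $H_\alpha,H_\beta\subset\cH$ be the ranges of $\alpha(1),\beta(1)$. Operators between these spaces are extended by zero to $\cH$.

\begin{lemma}
There is a contraction $\phi:H_\alpha\to H_\beta$ such that $\phi\approx\rho(1)$ and $\beta(g)\phi=\phi\alpha(g)$ for all $g\in\Gamma_{I\setminus\{u,v\}}$.
\end{lemma}

\begin{proof}
The group $\Gamma_{I\setminus\{u,v\}}$ acts unitarily on $\operatorname{Hom}(H_\alpha,H_\beta)$ by $Y\mapsto\beta(g)Y\alpha(g^{-1})$. Put $\phi_0=\beta(1)\alpha(1)\approx\rho(1)$. For $g\in G_l$ with $l\ne u,v$, we have $\beta(g)\phi_0\alpha(g^{-1})\approx\rho(g)\rho(g^{-1})\approx\phi_0$. By Lemma \ref{lem:angles}(1), the projection $\phi$ of $\phi_0$ on the fixed vectors satisfies $\phi\approx\phi_0$. It is the vector of least norm in the closed convex hull of the orbit of $\phi_0$, so it is a contraction.
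\end{proof}

\subsection{The local corrections}

Let $\cJ$ be the family of sets $J$ with $\{u,v\}\subseteq J\subseteq I$ and $|J|\le4$. No $J\in\cJ$ contains a path from $u$ to $v$. Hence $J$ has a \emph{splitting} $J=J_u\sqcup J_v$, with $u\in J_u$, $v\in J_v$ and no edges between the parts. Given a splitting, put
$$A=\Gamma_{J_u},\qquad A_0=\Gamma_{J_u\setminus u},\qquad B=\Gamma_{J_v},\qquad B_0=\Gamma_{J_v\setminus v}.$$
By (R2), $\Gamma_J=A\times B$ is finite and has the subgroups $\Gamma_{J\setminus v}=A\times B_0$ and $\Gamma_{J\setminus u}=A_0\times B$. We regard $\alpha$ as a representation of the first and $\beta$ as a representation of the second. Then $\phi$ is equivariant for $A_0\times B_0$. Consider the induced representations
\begin{align*}
\cA_J&=\{h:\Gamma_J\to H_\alpha\ :\ h(xy)=\alpha(y^{-1})h(x)\text{ for all }y\in\Gamma_{J\setminus v}\},\\
\cB_J&=\{f:\Gamma_J\to H_\beta\ :\ f(xy)=\beta(y^{-1})f(x)\text{ for all }y\in\Gamma_{J\setminus u}\}.
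\end{align*}
The group $\Gamma_J$ acts on both by left translation, which we denote by $\pi_J$. Define an equivariant contraction $M_J:\cA_J\to\cB_J$ by
$$\langle M_Jh,f\rangle=\E_{x\in\Gamma_J}\langle\phi h(x),f(x)\rangle,$$
and put $S_J=M_JM_J^*$ and $T_J=M_J^*M_J$. Let $\ev$ denote evaluation at the identity. For a threshold $\theta\in[\frac13,\frac23]$, to be chosen later, put
$$\Pi_J=\chi_\theta(S_J),\qquad H_J=\Pi_J\cB_J,\qquad V_J=\ev|_{H_J}:H_J\to H_\beta .$$
The space $H_J$ is an exact representation of $\Gamma_J$. None of these objects depends on the splitting.

A splitting gives convenient formulas. By restriction, $\cB_J$ is the space of functions $f:A\to H_\beta$ with $f(aa_0)=\beta(a_0^{-1})f(a)$ for $a_0\in A_0$. The group $A$ acts by translation, and $B$ acts pointwise through $\beta$. Symmetrically, $\cA_J$ is a space of functions on $B$, on which $A$ acts pointwise through $\alpha$. If $Y$ is an $A$-equivariant map from a unitary representation of $A$ to $\cB_J$, then
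\begin{equation}\label{eq:ev}
\|Y\|^2=\E_{a\in A}\|\ev\circ\,\pi_J(a^{-1})Y\|^2=\|\ev\circ\,Y\|^2 .
\end{equation}

Define contractions $R:\cH\to\cB_J$ and $R':\cH\to\cA_J$ by
$$(R\xi)(a)=\phi\,\alpha(a^{-1})\xi,\qquad (R'\xi)(b)=\phi^*\beta(b^{-1})\xi .$$
The equivariance of $\phi$ shows that these are well defined. It also gives $\pi_J(x)R=R\alpha(x)$ for $x\in A\times B_0$, and $\pi_J(x)R'=R'\beta(x)$ for $x\in A_0\times B$. Therefore
\begin{equation}\label{eq:inv}
Q=RR^*\text{ commutes with }A\times B_0,\qquad Q'=R'R'^*\text{ commutes with }A_0\times B .
\end{equation}
Writing $x=ab$ in the definition of $M_J$, we get
$$(M_Jh)(a)=\E_{b\in B}\,\beta(b)\phi\,\alpha(a^{-1})h(b)=R'^*\pi_J(a^{-1})h .$$
Symmetrically, $(M_J^*f)(b)=R^*\pi_J(b^{-1})f$. Hence
\begin{equation}\label{eq:avg}
S_J=\E_{b\in B}\,\pi_J(b)Q\pi_J(b)^*,\qquad T_J=\E_{a\in A}\,\pi_J(a)Q'\pi_J(a)^* .
\end{equation}
Finally, $W_J=M_Jf_\theta(T_J)$ is an equivariant partial isometry with $W_J^*W_J=\chi_\theta(T_J)$ and $W_JW_J^*=\Pi_J$. Since $\ev\circ M_J=R'^*$,
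\begin{equation}\label{eq:V}
V_J=R'^*f_\theta(T_J)W_J^*|_{H_J},\qquad\text{and in particular }\|V_J\|_\op\le\sqrt3 .
\end{equation}

\begin{lemma}\label{lem:local}
For every $J\in\cJ$, every splitting and every $\theta$:
\begin{enumerate}
\item $Q\approx S_J\approx S_J^2$ and $Q'\approx T_J\approx T_J^2$.
\item $V_J^*V_J\approx1_{H_J}$, and $V_J\pi_J(g)V_J^*\approx\rho(g)$ for all $g\in\Sigma_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in A$ and $b\in B$. By (R2), each is a product of at most $D$ elements of the groups $G_l$. No node of $J_u$ is adjacent to a node of $J_v$, so the $\rho$-images of a factor of $a$ and a factor of $b$ commute up to $2\eps$. Hence $\alpha(a)\beta(b)\approx\beta(b)\alpha(a)$. So $\sigma(ab)=\alpha(a)\beta(b)$ is a uniform $C\eps$-representation of $A\times B$. Also $\sigma\approx\rho$ on $\Sigma_J$, because a set of at most two nodes either lies in one part of the splitting or consists of two non-adjacent nodes.

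Recall that $\phi\approx\alpha(1)\approx\beta(1)$. For every $a$ we thus have $\beta(b)\phi\alpha(a^{-1})\approx\phi\alpha(a^{-1})\beta(b)$. Taking the quadratic mean over $a$ gives $\pi_J(b)R\approx R\beta(b)$. Hence $\pi_J(x)R\approx R\sigma(x)$ for all $x\in\Gamma_J$. Moreover, $R^*R=\E_a\,\alpha(a)\phi^*\phi\,\alpha(a^{-1})\approx\sigma(1)$. So Lemma \ref{lem:rounding} applies, and by \eqref{eq:inv} and \eqref{eq:avg} its operator $S$ is $S_J$. We obtain
$$Q\approx S_J\approx S_J^2\approx\Pi_J,\qquad R^*\Pi_J\pi_J(x)R\approx\sigma(x).$$
Exchanging $u$ and $v$ gives the rest of (1).

The map $(1-Q)|_{H_J}$ is $A$-equivariant and has norm at most $\|\Pi_J-Q\|$. By \eqref{eq:ev},
$$V_J\approx\ev\circ\,Q|_{H_J}=\phi R^*|_{H_J}\approx R^*|_{H_J}.$$
Using the bound in \eqref{eq:V}, we get $V_J^*V_J\approx\Pi_JQ\Pi_J\approx\Pi_J$ and $V_J\pi_J(g)V_J^*\approx\sigma(g)\approx\rho(g)$.
\end{proof}

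\subsection{Comparing the local corrections}

Put $\eta=\sqrt\lambda\,\eps$. For $J\subseteq J'$ in $\cJ$, a \emph{transition} is a $\Gamma_J$-equivariant contraction $U:H_{J'}\to H_J$ such that
$$U^*U\approx_\eta1,\qquad UU^*\approx_\eta1,\qquad V_JU\approx_\eta V_{J'} .$$
A composition of two transitions is a transition, with a larger constant. By \eqref{eq:ev}, any two transitions $U,\widetilde U:H_{J'}\to H_J$ satisfy
\begin{equation}\label{eq:unique}
\|U-\widetilde U\|=\|V_JU-V_J\widetilde U\|\le C\eta .
\end{equation}

\begin{lemma}\label{lem:transition}
There is $\theta\in[\frac13,\frac23]$ for which a transition exists for all $J\subseteq J'$ in $\cJ$.
\end{lemma}

\begin{proof}
Since $|J'\setminus J|\le2$, it suffices to treat $J'=J\cup\{l\}$ with $l\notin J$. Choose a splitting of $J'$ and use the induced splitting of $J$. There are two cases.

\emph{Case 1: $l\in J'_v$.} The groups $A,A_0$ are the same for $J$ and $J'$. As spaces of functions on $A$, we therefore have $\cB_J=\cB_{J'}$, with the same maps $\ev$, $R$ and $Q$. The action of $\Gamma_J$ is the restriction of the action of $\Gamma_{J'}$.

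Let $\Gamma_{J'_v}$ act by conjugation on the operators of this space. This is an exact unitary representation for the Hilbert--Schmidt norm. By \eqref{eq:inv} and \eqref{eq:avg}, in this representation
$$Q=E_{J'_v\setminus v}Q,\qquad S_J=E_{J'_v\setminus l}Q,\qquad S_{J'}=E_{J'_v}Q .$$
Since $S_{J'}$ is fixed by the whole group,
$$S_J-S_{J'}=\bigl(E_{J'_v\setminus l}E_{J'_v\setminus v}-E_{J'_v}\bigr)(Q-S_{J'}).$$
Lemmas \ref{lem:angles}(2) and \ref{lem:local}(1) give $\|S_J-S_{J'}\|\le C\lambda\eps$. Lemmas \ref{lem:threshold} and \ref{lem:local}(1) now give
\begin{equation}\label{eq:case1}
\E_\theta\|\Pi_J-\Pi_{J'}\|^2\le C\lambda\eps^2 .
\end{equation}

\emph{Case 2: $l\in J'_u$.} Now $\cA_J=\cA_{J'}$, with the same map $R'$. The same argument with $Q'$ gives $\|T_J-T_{J'}\|\le C\lambda\eps$, and so
\begin{equation}\label{eq:case2}
\E_\theta\Bigl(\|\chi_\theta(T_J)-\chi_\theta(T_{J'})\|^2+\|f_\theta(T_J)-f_\theta(T_{J'})\|^2\Bigr)\le C\lambda\eps^2 .
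\end{equation}

There are at most $2k^2$ pairs $(J,J')$. So we can fix one $\theta$ for which all the quantities averaged in \eqref{eq:case1} and \eqref{eq:case2} are at most $C\eta^2$.

In Case 1, take $U=\Pi_J|_{H_{J'}}$. It is a $\Gamma_J$-equivariant contraction. Both $\|U^*U-1\|$ and $\|UU^*-1\|$ are at most $\|\Pi_J-\Pi_{J'}\|$. By \eqref{eq:ev},
$$\|V_JU-V_{J'}\|=\|(\Pi_J-1)\Pi_{J'}\|\le\|\Pi_J-\Pi_{J'}\| .$$

In Case 2, take $U=W_JW_{J'}^*|_{H_{J'}}$, which is again a $\Gamma_J$-equivariant contraction. Both $\|U^*U-1\|$ and $\|UU^*-1\|$ are at most $\|\chi_\theta(T_J)-\chi_\theta(T_{J'})\|$. By \eqref{eq:V}, on $H_{J'}$ we have
$$V_JU=R'^*f_\theta(T_J)W_{J'}^*\approx_\eta R'^*f_\theta(T_{J'})W_{J'}^*=V_{J'} .$$
In both cases $U$ is a transition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Fix $\theta$ as in Lemma \ref{lem:transition} and put $J_0=\{u,v\}$. For each $J\in\cJ$ choose a transition $U_J:H_J\to H_{J_0}$, and define
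$$\tau_J(g)=U_J\pi_J(g)U_J^*\qquad(g\in\Gamma_J).$$
Then $\tau_J(g)\tau_J(h)\approx_\eta\tau_J(gh)$ and $\tau_J(g^{-1})=\tau_J(g)^*$.

Let $J\subseteq J'$, and let $U:H_{J'}\to H_J$ be a transition. By \eqref{eq:unique}, $U_{J'}\approx_\eta U_JU$. So for $g\in\Gamma_J$,
\begin{equation}\label{eq:compatible}
\tau_{J'}(g)\approx_\eta U_JU\pi_{J'}(g)U^*U_J^*=U_J\pi_J(g)UU^*U_J^*\approx_\eta\tau_J(g).
\end{equation}

For $g\in\Sigma_I$, let $e(g)$ be the smallest set with $g\in G_{e(g)}$, and put $\tau(g)=\tau_{e(g)\cup J_0}(g)$. If $g,h\in G_e$, then \eqref{eq:compatible} compares each of $\tau(g),\tau(h),\tau(gh)$ with the corresponding value of $\tau_{e\cup J_0}$. Hence $\tau(g)\tau(h)\approx_\eta\tau(gh)$. Also $\tau(g^{-1})=\tau(g)^*$.

By Lemmas \ref{lem:local}(2) and \ref{lem:isometry}, there is an isometry $\iota:H_{J_0}\to\cH$ with $\iota\approx V_{J_0}$. Put $\rho'(g)=\iota\tau(g)\iota^*$. Conjugation by an isometry does not change the defect, so $\rho'$ is a $C\eta$-representation. Finally, with $J=e(g)\cup J_0$,
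$$\rho'(g)\approx V_{J_0}U_J\pi_J(g)U_J^*V_{J_0}^*\approx V_J\pi_J(g)V_J^*\approx\rho(g),$$
by Lemma \ref{lem:local}(2).
\end{proof}

\section{Stability of Kac--Moody groups and expansion of their coset complexes}\label{sec:main}

In this section constants depend only on the graph $\cD$. We begin with the base of the induction.

\begin{lemma}\label{lem:base}
If $\cD$ is of finite type, there is $C$ such that $\Gamma_\cD(\F_q)$ is $C$-stable for every $q\ge4$.
\end{lemma}

\begin{proof}
Consider non-empty words in the alphabet $\Sigma_I$. A \emph{move} replaces two consecutive letters that lie in a common $G_e$ by their product, or does the reverse. Words modulo moves form the group $\Gamma_\cD(F)$. So by Theorem \ref{thm:CT}, over any field with at least four elements, two words with the same value in the Chevalley group are connected by moves.

Let $L$ be the constant of bounded generation. We claim that, for words of length at most $2L$ over $\F_q$, the number of moves needed is bounded independently of $q$. If not, there are fields $\F_{q_i}$ and such pairs of words that need at least $i$ moves. Passing to a subsequence, the lengths of the words and the sets $e$ of their letters are constant. The sequence defines two words over a non-principal ultraproduct $F$ of the fields. They have the same value in the Chevalley group over $F$, since this is a polynomial condition on the letters. So they are connected by some number $m$ of moves. This chain of moves is a solution of a finite system of polynomial equations. By \L o\'s's theorem it gives a chain of $m$ moves over $\F_{q_i}$ for infinitely many $i$, a contradiction.

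Let $\rho$ be an $\eps$-representation, and extend it multiplicatively to words. A move changes its value by at most $\eps$. For each $g$ in the finite group $\Gamma_\cD(\F_q)$, choose a word $w_g$ of length at most $L$ with value $g$, using a single letter if $g\in\Sigma_I$. By the claim, $g\mapsto\rho(w_g)$ is a uniform $C\eps$-representation. Apply Corollary \ref{cor:GH}.
\end{proof}

Call a graph \emph{sparse} if it has no cycle of length less than $8$, all degrees are at most $3$, and no two nodes of degree $3$ are adjacent. Examples are the cycles of length $N\ge8$, and the diagram $E_{10}$, which is a tree with three legs of lengths $1,2,6$.

\begin{theorem}\label{thm:main}
For every sparse graph $\cD$ there are $q_0,C$ such that $\Gamma=\Gamma_\cD(\F_q)$ is $C$-stable for every $q\ge q_0$, and the following holds. Let $\rho:\Sigma_I\to\U(n)$ satisfy $\|\rho(g)\rho(h)-\rho(gh)\|_n\le\eps$ whenever $g,h$ lie in a common $G_e$. Then there are $n\le n'\le(1+C\eps^2)n$ and a homomorphism $\pi:\Gamma\to\U(n')$ with
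$$\|\rho(g)\oplus0-\pi(g)\|_n\le C\eps\qquad\text{for all }g\in\Sigma_I.$$
\end{theorem}

\begin{proof}
We prove $C$-stability by induction on the number of nodes. Induced subgraphs of a sparse graph are sparse. Suppose that $\cD$ has two nodes $u,v$ at distance at least $4$. By induction, $\Gamma_{I\setminus u}$ and $\Gamma_{I\setminus v}$ are $C_0$-stable for all large $q$, with $C_0$ independent of $q$. By Lemma \ref{lem:regular}, Theorem \ref{thm:ltg} applies as soon as $2q^{-1/2}\le\lambda_0$.

Otherwise $\cD$ is connected and has no path with four edges, since the ends of such a path are at distance $4$ when there is no cycle shorter than $8$. So $\cD$ is a tree of diameter at most $3$. By the conditions on degrees, it is one of $A_1,A_2,A_3,A_4,D_4,D_5$. Lemma \ref{lem:base} applies.

For the second statement, embed $\C^n$ in $\cH$, with orthogonal projection $p$. Unitarity gives $\|\rho(1)-p\|\le\eps\sqrt n$, so $\rho$ is a $2\eps\sqrt n$-representation. Let $\pi$ be a $0$-representation within $C\eps\sqrt n$ of it, and let $n'$ be the rank of $p'=\pi(1)$. Then $|n-n'|\le\|p-p'\|^2\le C\eps^2n$. If $n'<n$, add a trivial summand of dimension $n-n'$, which changes $\pi$ by at most $C\eps\sqrt n$. By Lemma \ref{lem:isometry} applied to $p'|_{\C^n}$, there is an isometry of $\C^n$ into the range of $p'$ that is within $C\eps\sqrt n$ of the inclusion. Use it to identify this range with $\C^n\oplus\C^{n'-n}$.
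\end{proof}

\subsection{Non-hyperlinear groups and stable lattices}

Let $\Gamma$ be as in Theorem \ref{thm:main}, and suppose that $\gamma\in\Gamma$ is trivial in every finite quotient. Then \emph{$\gamma$ is trivial under every homomorphism to a metric ultraproduct of the groups $(\U(n),\|\cdot\|_n)$}. Indeed, such a homomorphism is given on the finite set $\Sigma_I$ by maps whose defects tend to $0$ along the ultrafilter. By Theorem \ref{thm:main}, these maps are asymptotically close to finite dimensional representations. The representations kill $\gamma$, since finitely generated linear groups are residually finite by Malcev's theorem.

\begin{corollary}
Let $\cD$ be sparse, connected, and of neither finite nor affine type, for example $E_{10}$. For all large $q$, every homomorphism from $\Gamma_\cD(\F_q)$ to a metric ultraproduct of the groups $(\U(n),\|\cdot\|_n)$ is trivial. Thus $\Gamma_\cD(\F_q)$ is not hyperlinear, and its quotient by the center is a finitely presented simple group that is not hyperlinear.
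\end{corollary}

\begin{proof}
By Theorem \ref{thm:CR}, a normal subgroup of finite index surjects on the quotient by the center. So every finite quotient of $\Gamma_\cD(\F_q)$ is Abelian, and hence trivial because the group is perfect. The observation above applies to every element.
\end{proof}

\begin{corollary}\label{cor:affine}
Let $\cD$ be a cycle of length $N\ge8$, let $q$ be large, and put $\Gamma=\Gamma_\cD(\F_q)$ and $\Lambda=\SL_N(\F_q[t,t^{-1}])$. Every finite dimensional unitary representation of $\Gamma$ factors through $\Lambda$. The group $\Lambda$ is flexibly Hilbert--Schmidt stable with a linear rate, and $\Gamma$ is not hyperlinear.
\end{corollary}

\begin{proof}
Put $\mathcal R=\F_q[t,t^{-1}]$, and let $Z\cong\F_q^\times$ be the kernel of $\Gamma\to\Lambda$. We show that $Z$ is trivial in every finite quotient of $\Gamma$. We use two facts on Steinberg groups. Every central extension of $\St_N(\mathcal R)$ splits for $N\ge5$ \cite[\S5]{Mil71}. Also, $\St_N(\overline{\mathcal R})=\SL_N(\overline{\mathcal R})$ for every finite quotient ring $\overline{\mathcal R}$ of $\F_q[t]$ and every $N\ge3$ \cite{DS75,vdK76}.

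By the first fact, $\St_N(\mathcal R)\to\Lambda$ lifts to $\Gamma$. The lift is onto because $\Gamma$ is perfect. Fix a finite quotient of $\Gamma$, and let $\mathfrak a$ be the set of $a\in\mathcal R$ for which the Steinberg generator $x_{1,2}(a)$ is trivial in it. By the commutator relations, $\mathfrak a$ is an ideal, and all $x_{i,j}(a)$ with $a\in\mathfrak a$ are trivial in the quotient. The ring $\mathcal R/\mathfrak a$ is finite, so it is a quotient of $\F_q[t]$. Hence the map from $\St_N(\mathcal R)$ to our finite quotient factors through $\St_N(\mathcal R/\mathfrak a)=\SL_N(\mathcal R/\mathfrak a)$, and so through $\Lambda$. Thus it kills $Z$.

The first claim follows from Malcev's theorem, and the last from the observation above. For stability, fix a finite presentation of $\Lambda$ and write the images of the elements of $\Sigma_I$ as words in its generators. An assignment of unitaries with defect $\eps$ then gives a map as in Theorem \ref{thm:main}, with defect at most a constant times $\eps$. The constant depends on $q$ and the presentation, but not on $n$. The nearby representation of $\Gamma$ factors through $\Lambda$. It is also close to the assignment on the chosen generators, since these are fixed words in $\Sigma_I$.
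\end{proof}

\subsection{Cocycle expansion over the unitary groups}

Keep the notation of Corollary \ref{cor:affine}. For $0\le i<N$, let $D_i$ be the diagonal matrix with $i$ entries $t$ followed by $N-i$ entries $1$. Put $K_i=D_i\SL_N(\F_q)D_i^{-1}$, which is the image of $\Gamma_{I\setminus i}$ in $\Lambda$. For $s\ge2$, map $t$ to a generator of the field $\F_{q^s}$ over $\F_q$. This gives a surjection $\Lambda\to G=\SL_N(\F_{q^s})$. It is injective on each $K_i$ and preserves their pairwise intersections, because the image of $t$ is not in $\F_q$.

Let $X^{(s)}$ be the coset complex whose faces are the sets $\{gK_i:i\in J\}$, with $g\in G$ and $J\subseteq I$. Each vertex lies in at most $|\SL_N(\F_q)|$ maximal faces. A random edge or triangle is obtained from a uniform $g$ and a uniform pair or triple of indices. As in \cite{KOW}, a $1$-cochain over $\U(n)$ is a map $\phi$ on oriented edges with $\phi(y,x)=\phi(x,y)^{-1}$. It is a cocycle if $d_1\phi(x,y,z)=\phi(x,y)\phi(y,z)\phi(z,x)$ is the identity on all triangles.

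\begin{theorem}
For every $N\ge8$ there are $q_0,C$ such that the following holds for all $q\ge q_0$, $s\ge2$ and $n\ge1$. Let $\phi$ be a $1$-cochain on $X^{(s)}$ over $\U(n)$, and put $\eps^2=\E\|d_1\phi-1\|_n^2$. Then there are $n\le n'\le(1+C\eps^2)n$ and a cocycle $\psi$ over $\U(n')$ with
$$\E\|\phi\oplus0-\psi\|_n^2\le C\eps^2 .$$
\end{theorem}

\begin{proof}
Put $\phi_{ij}(g)=\phi(gK_i,gK_j)$, $\phi_{ii}=1$ and $\delta=\eps\sqrt{n|G|}$. For families of operators indexed by $g\in G$, write $Y_g\sim Y'_g$ if $\sum_g\|Y_g-Y'_g\|^2\le C\delta^2$.

\emph{From the cochain to a representation.} Embed $\bigoplus_{g\in G}\C^n$ in $\cH$, and let $p_g$ be the projection on the summand of $g$. Let $r_i(g):\C^n\to\cH$ be $\phi_{0i}(g)$ followed by the inclusion of this summand. The definition of $\eps$ gives $r_j(g)\sim r_i(g)\phi_{ij}(g)$. Define a representation $\rho_i$ of $K_i$ by $\rho_i(\kappa)r_i(g\kappa)=r_i(g)$.

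For $\kappa\in K_i\cap K_j$ we have $\phi_{ij}(g\kappa)=\phi_{ij}(g)$. Hence $\rho_i(\kappa)r_j(g\kappa)\sim r_j(g)$, which means $\rho_i(\kappa)\approx_\delta\rho_j(\kappa)$. Each $G_e$ maps into $K_i$ for $i\notin e$, so the $\rho_i$ define a $C\delta$-representation of $\Gamma$. By Theorem \ref{thm:main}, Corollary \ref{cor:affine}, and bounded generation of $K_i$, there is a finite dimensional representation $\pi$ of $\Lambda$ with
\begin{equation}\label{eq:close}
\pi(\kappa)\approx_\delta\rho_i(\kappa)\qquad\text{for all }i\text{ and all }\kappa\in K_i .
\end{equation}

\emph{Recovering the fibers.} The group $\Lambda$ acts unitarily on families of operators on the range of $\pi(1)$, by $(\gamma\cdot Y)_g=\pi(\gamma)Y_{g\gamma}\pi(\gamma)^*$. The $p_g$ are mutually orthogonal, and $\rho_i(\kappa)p_{g\kappa}\rho_i(\kappa)^*=p_g$. So \eqref{eq:close} gives $\pi(\kappa)p_{g\kappa}\pi(\kappa)^*\sim p_g$ for every $\kappa\in K_i$. Apply Lemma \ref{lem:angles}(1) to the family $\pi(1)p_g\pi(1)$. We obtain an invariant family of operators $0\le Y_g\le1$ with $Y_g\sim p_g$.

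Put $p'_g=\chi_{1/2}(Y_g)$. This family is invariant. As $p'_g$ is a nearest projection to $Y_g$, we have $p'_g\sim p_g$. By invariance the $p'_g$ have a common rank $n'$. Since $|n-n'|\le\|p_g-p'_g\|^2$, we get $|n-n'|\le C\eps^2n$. If $n'<n$, add a trivial summand of dimension $n-n'$ to $\pi$, and add the same summand to every $p'_g$. This preserves all the estimates, so we may assume $n'\ge n$.

\emph{The cocycle.} Apply Lemma \ref{lem:isometry} to $p'_gr_i(g)$ and extend the resulting isometry. This gives isometries $\tilde r_i(g)$ from $\C^{n'}$ onto the range of $p'_g$, with $\tilde r_i(g)\sim r_i(g)\oplus0$. In each coset of $K_i$ choose a uniformly random representative $g$, and put $r'_i(g\kappa)=\pi(\kappa^{-1})\tilde r_i(g)$ for $\kappa\in K_i$. Since $r_i(g\kappa)=\rho_i(\kappa^{-1})r_i(g)$, the expected value of $\sum_g\|r'_i(g)-r_i(g)\oplus0\|^2$ is at most
$$2\sum_{g\in G}\|\tilde r_i(g)-r_i(g)\oplus0\|^2+2\,\E_{\kappa\in K_i}\|\pi(\kappa)-\rho_i(\kappa)\|^2\le C\delta^2 .$$
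Fix a choice that achieves this bound, for each $i$, and put $\psi_{ij}(g)=r'_i(g)^*r'_j(g)$. All the $r'_i(g)$ are isometries onto the same space, so $\psi_{ij}(g)\in\U(n')$ and $\psi_{ij}\psi_{jk}\psi_{ki}=1$. Moreover $\psi_{ij}(g\kappa)=\psi_{ij}(g)$ for $\kappa\in K_i\cap K_j$, so $\psi$ is a cocycle on $X^{(s)}$. Finally,
$$\psi_{ij}(g)\sim r_i(g)^*r_j(g)\oplus0\sim\phi_{ij}(g)\oplus0 .$$
Dividing by $n|G|$ gives the theorem.
\end{proof}

\end{document}
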